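\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem*{JV}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{On the probability that TASEP follows a subsolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how unlikely it is for the TASEP height function to follow a profile which grows more slowly than the hydrodynamic equation prescribes. Olla and Tsai placed these deviations between the speeds $N$ and $N^2$ and asked for their order. We show that staying within distance $\eps$ of such a profile has probability $\exp(-\Theta(N/\eps))$ throughout the range $1/N\ll\eps\ll1$, so that every intermediate speed occurs. When the profile does not stall, we compute the constant as the integral of an explicit function of its gradient. The bound is attained by planting a family of slow lines and ruling out shortcuts between them.
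\end{abstract}

\section{Introduction}
Consider the totally asymmetric simple exclusion process (TASEP) on $\ZZ$, described by an integer-valued height function with $h(t,x+1)-h(t,x)\in\{0,1\}$. Each site carries an independent rate one Poisson clock. When the clock at $x$ rings, we set
\begin{equation}\label{eq:update}
h(t,x)=\min\{h(t-,x-1)+1,\ h(t-,x+1)\}.
\end{equation}
The increments equal to one are the particles, and they jump to the left. Put $f(r)=r(1-r)$. The rescaled height $N^{-1}h(Nt,Nx)$ converges to the Hopf--Lax solution of $\varphi_t=f(\varphi_x)$.

Departures from this limit have been studied at two speeds. At speed $N$, Jensen and Varadhan \cite{Jen,Var} proved an upper bound in terms of entropy production, and Quastel and Tsai \cite{QT} proved a full large deviation principle. Only profiles which solve the equation almost everywhere have finite rate at this speed. At speed $N^2$, Olla and Tsai \cite{OT} proved upper and lower bounds. Both of their rate functions vanish on \emph{subsolutions}, the profiles with $\varphi_t\le f(\varphi_x)$.

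A subsolution which is not a solution is therefore too expensive for the first theory and free in the second. Olla and Tsai \cite[Section 1.2]{OT} left open the question: \emph{what is the order of these deviations?}

The answer depends on how closely the profile must be followed. We ask that the rescaled height stay within $\eps$ of $\varphi$ on a space-time window $\Omega$. For $1/N\ll\eps\ll1$ and a profile which does not stall, we show that this has probability
\begin{equation}\label{eq:headline}
\exp\Bigl(-\frac{N}{2\eps}\Bigl(\iint_\Omega W(\varphi_t,\varphi_x)\,dt\,dx+o(1)\Bigr)\Bigr),
\end{equation}
with $W$ given explicitly in \eqref{eq:W}. This is an analogue for a growing interface of Mogul'skii's small deviation theorem for random walks \cite{Mog}. For fixed $\eps$, the principle of \cite{QT} reduces the question to a variational problem. It does not evaluate that problem, and it does not apply when $\eps$ shrinks with $N$.

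Three mechanisms account for \eqref{eq:headline}.
\begin{enumerate}[label=(\Alph*)]
\item Tilting the clocks along one line holds back the interface on both sides of it. This makes a valley, at a cost proportional to the length of the line.
\item The interface climbs out of a valley at a definite slope. To keep it in the tube we need order $1/\eps$ lines, each of length of order $N$.
\item The clocks between the lines must not offer shortcuts, which would drag the interface through the floor of the tube. Excluding all shortcuts has a cost of lower order.
\end{enumerate}
The pairing of (A) with (C) comes from the work of McKeown and Nakajima \cite[Section 4 and Appendix B]{MN} on the most likely geodesic in last passage percolation, which builds on \cite{ABGS}. They make one prescribed path optimal by tilting its weights, and then show that it is comparatively cheap to hold the competing passage times near or below the limit shape. We do this for a diverging number of paths at once. Our tube has a floor as well as a ceiling, so each tilt is switched on only where it is needed.

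Slowing TASEP along a grid of stationary columns goes back to the intermittent construction of \cite{OT}, and Verges \cite{Ver} uses a related sparse modification in first passage percolation. We shall see that stationary columns do not in general give the right constant. For the matching upper bound we test the entropy production against the height function itself. This is a form of the div--curl argument of Tartar \cite{Tar}; see \cite{GJO} for related estimates on Burgers' equation.

\subsubsection*{Note on the use of artificial intelligence}
This paper, including its proofs, was written by an AI system.

\section{Results}
\subsection*{Notation and preliminaries}
Let
\[
\Delta=\{(\kappa,\rho):0\le\rho\le1,\ 0\le\kappa\le f(\rho)\}.
\]
A \emph{subsolution} is a Lipschitz function $\varphi:[0,\infty)\times\RR\to\RR$ with $\nabla\varphi=(\varphi_t,\varphi_x)\in\Delta$ almost everywhere. Fix one, write $\varphi_N(z)=N\varphi(z/N)$, and start TASEP from $h(0,x)=\lfloor\varphi_N(0,x)\rfloor$. A \emph{lattice point} is a point of $[0,\infty)\times\ZZ$. Fix a window $\Omega=[0,T]\times[-X,X]$ and define
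\[
\cT_N(a)=\bigl\{|h(z)-\varphi_N(z)|\le a\text{ for all lattice points }z\in N\Omega\bigr\}.
\]
Thus $a=\eps N$ and $N^2/a=N/\eps$. Except in Corollary~\ref{cor:fixed}, we assume that
\[
a\to\infty\quad\text{and}\quad a/N\to0.
\]
By monotonicity we may take $a$ to be an integer.

We use the path description of TASEP. A \emph{path} is a finite sequence of waits, during which time increases at a fixed site, and hops, which move to a neighbouring site at a fixed time. It is \emph{open} if, for each wait from $(s,x)$ to $(t,x)$, the set $(s,t]\times\{x\}$ contains no ring. Its \emph{cost} is the number of hops to the right. A path with displacement $x$ and cost $k$ has $2k-x$ hops, so $k\ge x_+$.

For lattice points $w,z$ with $w$ no later than $z$, let $d(w,z)$ be the least cost of an open path from $w$ to $z$. The height is constant during an open wait, so
\begin{equation}\label{eq:triangle}
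h(z)\le h(w)+d(w,z).
\end{equation}
Conversely, start at $z$ and go back in time. At each ring, hop to a neighbour attaining the minimum in \eqref{eq:update}. This \emph{backward path} is open, and the increase of $h$ along any portion of it equals the cost of that portion.

The limit shape of $d$ is
\[
g(t,x)=\max_{0\le r\le1}\,[tf(r)+rx]=
\begin{cases}(t+x)^2/4t,&|x|<t,\\ x_+,&|x|\ge t.\end{cases}
\]
It is subadditive, nondecreasing in $t$ and $\frac14$-Lipschitz in $t$. Mollifying $\varphi$ and integrating along a segment gives
\begin{equation}\label{eq:sub}
\varphi_N(z)-\varphi_N(w)\le g(z-w).
\end{equation}

For $0\le r_1<r_2\le1$, put
\begin{equation}\label{eq:Psi}
\begin{aligned}
\Psi(r_1,r_2)&=\int_{r_1}^{r_2}\frac{(r-r_1)(r_2-r)}{r(1-r)}\,dr\\
&=r_2-r_1-r_1r_2\log\frac{r_2}{r_1}-(1-r_1)(1-r_2)\log\frac{1-r_1}{1-r_2}.
\end{aligned}
\end{equation}
This is the cost per unit time of a valley with slope $r_1$ on its left and $r_2$ on its right. The next lemma is derived in Appendix~\ref{app:lpp} from known results on exponential last passage percolation.

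\begin{lemma}\label{lem:d}
\begin{enumerate}[label=(\alph*)]
\item For $t,y>0$ and $x\in\ZZ$,
\[
\PP\bigl(d(0,(t,x))<g((\sqrt t-y-2)_+^2,x)\bigr)\le e^{-y^2}.
\]
\item Given $\eta,K>0$, there is $c>0$ such that, for large $a$ and all $t,|x|\le Ka$,
\[
\PP\bigl(d(0,(t,x))>g(t,x)+\eta a\bigr)\le e^{-ca}.
\]
\item Fix $0<r_1<r_2<1$. If $x=(r_1+r_2-1)t+O(1)$ and $k=r_1r_2t+O(1)$ as $t\to\infty$, then
\[
\log\PP\bigl(d(0,(t,x))\le k\bigr)=-t\,\Psi(r_1,r_2)+o(t).
\]
\end{enumerate}
\end{lemma}

Our other input is the Jensen--Varadhan upper bound. Let
\[
\sigma(r)=r\log r+(1-r)\log(1-r),\qquad q(r)=f(r)\log\frac r{1-r}-r.
\]
Both are continuous on $[0,1]$, and $q'=\sigma'f'$. Fix positive integers $\Lambda$ and $K$, and run TASEP on a ring of $\Lambda a$ sites up to time $Ka$. Let $\varrho^a(t,x)$ be the occupation variable at time $at$ of the bond containing $ax$. We view $\varrho^a$ in the Skorokhod space of trajectories of densities $\RR/\Lambda\ZZ\to[0,1]$, where densities carry the weak topology. Set $I(\varrho)=\infty$ unless $\varrho_t=f(\varrho)_x$ in the sense of distributions. In that case set
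\begin{equation}\label{eq:JV}
I(\varrho)=\sup_\psi\iint\bigl[\psi_x\,q(\varrho)-\psi_t\,\sigma(\varrho)\bigr]\,dt\,dx,
\end{equation}
where $\psi$ ranges over smooth compactly supported functions $(0,K)\times\RR/\Lambda\ZZ\to[0,1]$.

\begin{JV}[\cite{Jen,Var}]
For every closed set $\mathcal C$,
\[
\limsup_{a\to\infty}\frac1a\log\max\PP(\varrho^a\in\mathcal C)\le-\inf_{\mathcal C}I,
\]
where the maximum is over deterministic initial configurations.
\end{JV}

The usual statement has $\Lambda=1$, particles jumping right, and a convergent sequence of initial configurations. The form above follows by rescaling, reflecting and passing to a subsequence.

\subsubsection*{A lower bound on the cost of slow growth}
For $p=(\kappa,\rho)\in\Delta$, let $D=f(\rho)-\kappa$ be the deficit in the growth rate. Call a pair $0\le r_1<\rho<r_2\le1$ \emph{admissible} for $p$ if $(\rho-r_1)(r_2-\rho)=D$. Equivalently, $p$ lies on the chord joining $(f(r_1),r_1)$ to $(f(r_2),r_2)$. Set $W(p)=0$ if $D=0$, and otherwise
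\begin{equation}\label{eq:W}
W(p)=D\,\min\Bigl\{\frac{\Psi(r_1,r_2)}{r_2-r_1}:(r_1,r_2)\text{ admissible for }p\Bigr\}.
\end{equation}
The integrand in \eqref{eq:Psi} lies in $(0,1]$, so $0<W\le D$ whenever $D>0$. The admissible pairs are parametrised by $\rho-r_1\in[D/(1-\rho),\rho]$, an interval which depends continuously on $p$. These two facts show that $W$ is continuous on $\Delta$.

\begin{theorem}\label{thm:upper}
For every subsolution $\varphi$,
\[
\limsup_{N\to\infty}\frac a{N^2}\log\PP(\cT_N(a))\le-\frac12\iint_\Omega W(\nabla\varphi).
\]
\end{theorem}

\subsubsection*{Slow lines attain the bound}
Heights never decrease, so the interface can reach the floor of the tube only if the floor rises to meet it. The exact constant therefore needs a hypothesis.

\begin{assumption}\label{ass:stall}
The profile does not \emph{stall}: $\varphi_t>0$ at almost every point of $\Omega$ where $0<\varphi_x<1$.
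\end{assumption}

Regions which are entirely empty or entirely full are allowed, so the step initial condition is covered.

\begin{theorem}\label{thm:lower}
For every subsolution $\varphi$,
\[
\liminf_{N\to\infty}\frac a{N^2}\log\PP(\cT_N(a))\ge-20\,|\Omega|.
\]
Under Assumption~\ref{ass:stall}, the right side may be replaced by $-\frac12\iint_\Omega W(\nabla\varphi)$.
\end{theorem}

Together the two theorems answer the question of \cite{OT}.

\begin{corollary}\label{cor:main}
Let $\varphi$ be a subsolution with $\varphi_t<f(\varphi_x)$ on a subset of $\Omega$ of positive measure. If $\eps\to0$ and $\eps N\to\infty$, then $-\log\PP(\cT_N(\eps N))$ is of order $N/\eps$. Under Assumption~\ref{ass:stall},
\[
\lim_{N\to\infty}\frac\eps N\log\PP(\cT_N(\eps N))=-\frac12\iint_\Omega W(\nabla\varphi).
\]
\end{corollary}

In particular, the resolution $\eps=N^{-\alpha}$ with $0<\alpha<1$ gives speed $N^{1+\alpha}$. The proofs apply along any subsequence of values of $N$, so a diagonal argument also gives the behaviour for small fixed $\eps$.

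\begin{corollary}\label{cor:fixed}
Under Assumption~\ref{ass:stall}, the upper and lower limits of $\frac\eps N\log\PP(\cT_N(\eps N))$ as $N\to\infty$ with $\eps$ fixed both converge to $-\frac12\iint_\Omega W(\nabla\varphi)$ as $\eps\to0$.
\end{corollary}

\subsubsection*{The form of the cost}
The ratio $\Psi/(r_2-r_1)$ is the average of $(r-r_1)(r_2-r)/f(r)$ over $[r_1,r_2]$. The numerator has average $(r_2-r_1)^2/6\ge2D/3$, with equality for the pair $\rho\pm\sqrt D$. Hence, for fixed $\rho\in(0,1)$,
\[
W(\kappa,\rho)\sim\frac{2D^2}{3\rho(1-\rho)}\qquad\text{as }D\to0.
\]
A valley moves at velocity $r_1+r_2-1$. A stationary one has $r_2-r_1\ge|1-2\rho|$, and for $\rho\ne\frac12$ it gives a cost of order $D$ instead of $D^2$. The optimal valleys must then move. At $\rho=\frac12$ they are stationary (Remark~\ref{rem:half}), and
\begin{equation}\label{eq:half}
W(\kappa,\tfrac12)=D-\kappa\sqrt D\,\log\frac{1+2\sqrt D}{1-2\sqrt D},\qquad D=\tfrac14-\kappa.
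\end{equation}

\begin{remark}
Assumption~\ref{ass:stall} cannot be dropped from the second part of Theorem~\ref{thm:lower}. If $\varphi(t,x)=\rho x$, then $h\ge\varphi_N-1$ always, and only half of the tube is available. The proof of Theorem~\ref{thm:upper}, run with $b=\frac12+\eta$, then gives twice the stated cost. For stalling profiles we determine the order but not the constant. For profiles which solve the equation almost everywhere, our results say only that the cost is $o(N/\eps)$.
\end{remark}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}
We bound the cost of staying in the tube on one box whose sides are large multiples of $a$, and then multiply over boxes. The constant comes from a moment inequality. For $p=(\kappa,\rho)\in\Delta$, define
\[
G_p(r)=(f(r)-\kappa)\,\sigma(r)-(r-\rho)\,q(r).
\]

\begin{lemma}\label{lem:moment}
Let $\nu$ be a probability measure on $[0,1]$ and put $p=(\int f\,d\nu,\int r\,d\nu)$. Then $\int G_p\,d\nu\ge W(p)$. Moreover, for $p$ in the interior of $\Delta$, the minimum in \eqref{eq:W} is attained at a pair with $0<r_1<r_2<1$.
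\end{lemma}

\begin{proof}
The measure $\nu$ has mean $\rho$ and variance $D$. If $D=0$, then $\nu=\delta_\rho$ and both sides vanish. Suppose $D>0$.

Given an admissible pair, let $\nu_0$ be the law on $\{r_1,r_2\}$ with mean $\rho$. It also has variance $D$. Put $\lambda=r_1+r_2-1$. On the support of $\nu_0$ we have $f(r)-\kappa=-\lambda(r-\rho)$, so that $G_p=-(r-\rho)(\lambda\sigma+q)$ there. Therefore
\begin{equation}\label{eq:twopoint}
\int G_p\,d\nu_0=\frac D{r_2-r_1}\int_{r_1}^{r_2}\sigma'(r)(2r-r_1-r_2)\,dr=\frac{D\,\Psi(r_1,r_2)}{r_2-r_1},
\end{equation}
where the last step is an integration by parts using $\sigma''=1/f$. If $\kappa=0$, then $\nu$ is supported on $\{0,1\}$ and \eqref{eq:twopoint} finishes the proof.

Now let $p$ be an interior point and write $y=r-\rho$. Differentiating gives
\[
G_p'=f'\sigma-q+(D+y^2)\sigma',\qquad G_p''=(D+y^2)\sigma''+2y\sigma'-2\sigma.
\]
Two further derivatives, with $\sigma''=\frac1r+\frac1{1-r}$, give
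\[
G_p^{(4)}(r)=\frac{2[D+\rho(\rho+r)]}{r^3}+\frac{2[D+(1-\rho)(2-\rho-r)]}{(1-r)^3}>0.
\]
For an admissible pair in $(0,1)$, let $Q$ be the polynomial of degree at most three which agrees with $G_p$ and $G_p'$ at $r_1$ and $r_2$. The remainder formula for Hermite interpolation shows that $G_p\ge Q$ on $[0,1]$. The cubic coefficient of $Q$ is
\[
\frac1{(r_2-r_1)^2}\Bigl[G_p'(r_1)+G_p'(r_2)-2\,\frac{G_p(r_2)-G_p(r_1)}{r_2-r_1}\Bigr].
\]
Let the pair range over the admissible family. At one end $r_1\to0$ while $r_2\to\rho+D/\rho<1$, and the coefficient tends to $-\infty$. At the other end it tends to $+\infty$. So it vanishes for some pair, and then $Q$ is quadratic. For this pair,
\[
\int G_p\,d\nu\ge\int Q\,d\nu=\int Q\,d\nu_0=\int G_p\,d\nu_0.
\]
By \eqref{eq:twopoint} the right side is at least $W(p)$. Taking $\nu$ to be the two-point law of any other admissible pair shows that our pair is a minimiser.
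\end{proof}

\begin{remark}\label{rem:half}
When $\rho=\frac12$, the function $G_p''$ is even in $y$. The cubic coefficient then vanishes at the pair $\frac12\pm\sqrt D$, which proves \eqref{eq:half}.
\end{remark}

Let $K\ge5$ be an integer and let $\mathcal R=[0,K]\times[2K,K^2-2K]$. Consider a TASEP $\tilde h$ on $\ZZ$ whose particles all start in $[0,K^2a]$. For $p\in\Delta$ and $b\in[\frac12,2]$, let $E_{p,b}$ be the event that, on $a\mathcal R$, the height $\tilde h$ is within $ba$ of some affine function with gradient $p$.

\begin{lemma}\label{lem:box}
There are numbers $\delta_K\to0$, not depending on $p$ or $b$, such that
\[
\limsup_{a\to\infty}\frac1a\log\max\PP(E_{p,b})\le-K^3\Bigl(\frac{W(p)}{2b}-\delta_K\Bigr).
\]
The maximum is over initial configurations as above.
\end{lemma}

\begin{proof}
The leftmost particle reaches $-K^3a$ by time $Ka$ with probability at most $\PP(\mathrm{Poisson}(Ka)\ge K^3a)\le e^{-K^3a}$. This is negligible, since $W/2b\le\frac14$. If it does not happen, the process agrees with TASEP on the ring formed from $[-2K^3a,(K^2+1)a]$, and $\tilde h$ is a constant plus the number of particles to the left.

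On $E_{p,b}$, the density $\varrho^a$ then lies in the closed set $\mathcal C$ of trajectories $\varrho$ with the following two properties. First, $\varrho$ vanishes for $x\in[-2K^3,-K^3]$. Second, for some constant $c$, the function
\[
U(t,x)=\int_{-K^3}^x\varrho(t,y)\,dy-\kappa t-\rho x-c
\]
satisfies $|U|\le b$ on $\mathcal R$. It is enough to bound $I$ from below on $\mathcal C$.

Take $\varrho\in\mathcal C$ with $I(\varrho)<\infty$. It is a weak solution which vanishes on an interval, so $U$ is Lipschitz with
\[
U_t=f(\varrho)-\kappa,\qquad U_x=\varrho-\rho.
\]
Choose a smooth cutoff $0\le\chi\le1$, supported in the interior of $\mathcal R$, with $\iint\chi=K^3-O(K^2)$ and $\iint|\nabla\chi|=O(K^2)$. The function
\[
\psi=\chi\,\frac{b-U}{2b}
\]
is Lipschitz and takes values in $[0,1]$. By mollification it may be used in \eqref{eq:JV}, and it gives
\[
I(\varrho)\ge\frac1{2b}\iint\chi\,\bigl[U_t\,\sigma(\varrho)-U_x\,q(\varrho)\bigr]-O(K^2)
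=\frac1{2b}\iint\chi\,G_p(\varrho)-O(K^2).
\]

Let $\nu$ be the law of $\varrho(t,x)$ when $(t,x)$ has density proportional to $\chi$, and put $p'=(\int f\,d\nu,\int r\,d\nu)$. Since $\iint\chi\nabla U=-\iint U\nabla\chi=O(K^2)$, we have $|p'-p|=O(1/K)$. Hence $G_p=G_{p'}+O(1/K)$ uniformly on $[0,1]$, and Lemma~\ref{lem:moment} gives
\[
I(\varrho)\ge K^3\,\frac{W(p')}{2b}-O(K^2).
\]
All implied constants are absolute. The uniform continuity of $W$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix $\eta\in(0,\frac12)$, put $b=1+\eta$, and take an integer $K>4/\eta$. Let $\cP$ be a finite subset of $\{p\in\Delta:\eta\le\rho\le1-\eta\}$ which is $\eta/(4K^2)$-dense in that set for the $\ell^1$ norm. Consider the boxes
\[
B=[iKa,(i+1)Ka]\times[jK^2a,(j+1)K^2a]\subset N\Omega.
\]
Call $B$ \emph{useful} if, on $B$, the function $\varphi_N$ is within $\eta a$ of an affine function $\ell$ with gradient $p_B\in\cP$. If there are several choices, take one which maximises $W(p_B)$.

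For a useful box with bottom time $s$, define a TASEP $\tilde h$ as follows. At time $s$ it agrees with $h$ on the bottom of $B$ and has no particles outside it. It uses the clocks of $h$ strictly between the vertical sides of $B$, and fresh independent clocks elsewhere.

We claim that on $\cT_N(a)$ we have $\tilde h(z)=h(z)$ for every lattice point $z=(t,x)\in B$ at distance at least $2Ka$ from the vertical sides. Note that $|h-\ell|\le ba$ on $B$. Let $k$ denote either $h$ or $\tilde h$, and put $\mu=\min\{\rho,1-\rho\}$, where $p_B=(\kappa,\rho)$. Then $\mu\ge\eta$ and $\mu\ge\kappa$. Suppose the backward path of $k$ from $z$ touches a vertical side, at site $y$, during $[s,t]$. Heights increase in time, so
\begin{align*}
k(z)&\ge h(s,y)+(x-y)_+\ge\ell(s,x)-ba+2\mu Ka\\
&\ge\ell(z)-ba+\mu Ka>\ell(z)+ba.
\end{align*}
This is impossible for $k=h$. The backward path of $h$ is therefore open for $\tilde h$, and $\tilde h(z)\le h(z)$. It is now impossible for $k=\tilde h$ as well, and so $h(z)\le\tilde h(z)$. This proves the claim.

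Thus $\cT_N(a)$ implies a translate of $E_{p_B,b}$ for each useful box. Given the past up to time $s$, the processes $\tilde h$ belonging to one row of boxes are independent. Condition row by row and apply Lemma~\ref{lem:box} to the finitely many gradients in $\cP$. Since $|B|=K^3a^2$, we get
\[
\log\PP(\cT_N(a))\le-\frac1a\sum_{B\text{ useful}}|B|\Bigl(\frac{W(p_B)}{2b}-\delta_K-o(1)\Bigr).
\]

Let $z$ be an interior point of $\Omega$ at which $\varphi$ is differentiable and $\eta\le\varphi_x\le1-\eta$. On the box containing $Nz$, the function $\varphi_N$ is within $o(a)$ of its tangent plane at $Nz$. So for large $N$ this box is useful, and $W(p_B)\ge W(\nabla\varphi(z))-\delta_K'$, where $\delta_K'\to0$ by uniform continuity. At almost every other point, $W(\nabla\varphi)\le\eta$. Fatou's lemma gives
\[
\liminf_{N\to\infty}\frac1{N^2}\sum_{B\text{ useful}}|B|\,W(p_B)\ge\iint_\Omega W(\nabla\varphi)-(\eta+\delta_K')|\Omega|.
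\]
Let $K\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}
We begin with clocks which offer no shortcuts, and then thin them along a family of lines. Fix $\eta\in(0,\frac1{20}]$ and put $\tau=\lfloor\eta a\rfloor$. All of our errors will be multiples of $\tau$.

The first ingredient is mechanism (C). It plays the part of the domination estimates in \cite{MN}, now for all pairs of points in a two-dimensional region. We prove it in Appendix~\ref{app:bulk}. Let $\Omega'=[0,T+1]\times[-X-1,X+1]$.

\begin{lemma}\label{lem:bulk}
Fix $K\ge1$. There is an event $\cG$ with $\log\PP(\cG)=-o(N^2/a)$ on which the following hold for all lattice points $w,z$ with $z\in N\Omega'$ and $w$ no later than $z$.
\begin{enumerate}[label=(\roman*)]
\item $d(w,z)\ge g(z-w)-\tau$.
\item $d(w,z)\le g(z-w)+\tau$, provided $\|z-w\|_\infty\le K\tau$.
\end{enumerate}
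\end{lemma}

We prove the second assertion of the theorem first, so Assumption~\ref{ass:stall} is in force.

\subsubsection*{Boxes and blocks}
Choose $\kappa_0>0$ so small that the set $\{0<\varphi_x<1,\ \varphi_t<\kappa_0\}\cap\Omega$ has area less than $\eta^2$. Put
\[
K_0=\lceil6/(\eta\kappa_0)\rceil,\qquad K=\lceil K_0/\eta^2\rceil.
\]
Choose a finite set $\cP$ in the interior of $\Delta$, all of whose points have $\kappa\ge\kappa_0/2$, with this property: each $p\in\Delta$ with $\kappa\ge\kappa_0$ is within $\ell^1$ distance $1/(2K)$ of some $p'\in\cP$ with $W(p')\le W(p)+\eta$. For each point of $\cP$, fix a minimising pair $0<r_1<r_2<1$ as in Lemma~\ref{lem:moment}.

Take the boxes $B=[iK\tau,(i+1)K\tau]\times[jK\tau,(j+1)K\tau]$, with $i\ge0$, which meet $N\Omega$. They form a rectangular array inside $N\Omega'$, and we sort them into three types.
\begin{itemize}
\item $B$ is \emph{frozen} if, on $B$, the function $\varphi_N$ is within $\tau$ of an affine function with gradient $(0,0)$ or $(0,1)$.
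\item Otherwise, $B$ is \emph{regular} if $\varphi_N$ is within $\tau$ on $B$ of an affine function $\ell$ with gradient $p_B\in\cP$. We make a choice which minimises $W(p_B)$.
\item The remaining boxes are \emph{irregular}.
\end{itemize}
Let $z$ be a point of differentiability of $\varphi$. If $\varphi_x(z)\in\{0,1\}$, the box containing $Nz$ is eventually frozen. If $\varphi_t(z)\ge\kappa_0$, it is eventually frozen or regular, and in the latter case $W(p_B)\le W(\nabla\varphi(z))+\eta$. By dominated convergence,
\begin{equation}\label{eq:areas}
\begin{aligned}
\sum_{B\text{ irregular}}|B|&\le(\eta^2+o(1))N^2,\\
\sum_{B\text{ regular}}|B|\,W(p_B)&\le\Bigl(\iint_\Omega W(\nabla\varphi)+O(\eta)+o(1)\Bigr)N^2.
\end{aligned}
\end{equation}
Here and below, $O(\eta)$ has a constant depending only on $\Omega$.

Next we define disjoint \emph{blocks} $S$. Each has a \emph{base point} and a decreasing event $A_S$ which depends only on the rings in $S$.

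A \emph{column block} is a set $(t,t+\tau]\times\{x\}$ with $t,x\in\tau\ZZ$. Its base point is $(t,x)$, and $A_S$ is the event that it contains no ring, so $\PP(A_S)=e^{-\tau}$. We use all column blocks which lie
\begin{itemize}
\item on a vertical side of any box,
\item in an irregular box, or
\item in the first $K_0\tau$ units of time of a regular box.
\end{itemize}
By \eqref{eq:areas} and the choice of $K$, their total length is at most
\begin{equation}\label{eq:columns}
(2\eta^2|\Omega|+\eta^2+o(1))\,N^2/\tau=(O(\eta)+o(1))\,N^2/a.
\end{equation}

Now let $B$ be regular, with $p_B=(\kappa,\rho)$, deficit $D$ and pair $(r_1,r_2)$. Write $B^*$ for the closed box left after removing its first $K_0\tau$ units of time. Put
\[
\lambda=r_1+r_2-1,\qquad A=2a-15\tau,\qquad P=\frac{A(r_2-r_1)}D\ge4A.
\]
The \emph{slow lines} of $B$ are the lines $x=\lambda t+kP$ with $k\in\ZZ$. Admissibility gives $\kappa+\rho\lambda=r_1r_2$, so $\ell$ grows at rate $r_1r_2$ along them. The \emph{nodes} of a slow line are the points $(t,\lfloor\lambda t+kP\rfloor)$ with $t\in\tau\ZZ$.

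For consecutive nodes $z=(t,x)$ and $z'$, the \emph{slanted block} with base point $z$ is $S=(t,t+\tau]\times[x-\tau,x+\tau]$. We use it if it lies in $B^*$ and avoids the vertical sides. Set
\[
A_S=\{d(z,z')\le\ell(z')-\ell(z)\}.
\]
A path which realises this event has at most $(r_1r_2+(1-r_1)(1-r_2))\tau+O(1)<\tau$ hops, so $A_S$ depends only on the rings in $S$. By Lemma~\ref{lem:d}(c), $-\log\PP(A_S)=\tau\Psi(r_1,r_2)+o(\tau)$.

The box $B$ contains at most $K(K\tau/P+1)$ slanted blocks, and $\Psi/P=W(p_B)/A$. Their total cost is therefore at most
\[
\frac{|B|\,W(p_B)}{A}+\frac{|B|}{K\tau}+o(|B|/a).
\]
Combining this with \eqref{eq:areas} and \eqref{eq:columns},
\begin{equation}\label{eq:cost}
\sum_S-\log\PP(A_S)\le\frac{N^2}a\Bigl(\frac12\iint_\Omega W(\nabla\varphi)+O(\eta)+o(1)\Bigr).
\end{equation}
The total number of blocks is $O(N^2/a^2)$, with a constant depending on $\eta$.

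\subsubsection*{Switching the tilts on}
Let $\omega$ be the Poisson process of rings. By the Harris inequality for Poisson processes \cite[Chapter 20]{LP}, conditioning on the decreasing event $A_S$ makes the rings in $S$ stochastically fewer. Strassen's theorem \cite{Str} then provides, independently for each block, a subset $\omega_S'\subset\omega\cap S$ with the conditional law.

For a deterministic set $J$ of blocks, let $\omega^J$ be obtained from $\omega$ by replacing $\omega\cap S$ with $\omega'_S$ for each $S\in J$. The law of $\omega^J$ has density at most $\prod_S\PP(A_S)^{-1}$ with respect to that of $\omega$.

We choose a random set $J$ of \emph{active} blocks, proceeding forward in time. Write $\hat h$ for the height function driven by $\omega^J$, and put $U=\hat h-\varphi_N$. A block with base point $z$ is active if and only if
\begin{equation}\label{eq:rule}
U(z)\ge-a+3\tau.
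\end{equation}
This is well defined, because $U(z)$ depends only on blocks which have ended by the time of $z$.

The function $U$ is $1$-Lipschitz in space, and it decreases at rate at most $\frac14$ in time. In the next two lemmas, $d$ refers to the original rings $\omega$, and $N$ is large.

\begin{lemma}\label{lem:floor}
On $\cG$, we have $U\ge-a$ at all lattice points of $N\Omega$.
\end{lemma}

\begin{proof}
Follow the backward path of $\hat h$ from a lattice point $z\in N\Omega$. Let $w$ be the latest ring of $\omega$ which lies in one of its waits. If there is none, let $w$ be the starting point of the path at time zero.

In the first case $w$ was deleted, so it lies in an active block. Then \eqref{eq:rule} gives $U(w)\ge-a+\tau$. In the second case $U(w)\ge-1\ge-a+\tau$. The portion of the path after $w$ is open for $\omega$. By Lemma~\ref{lem:bulk}(i) and \eqref{eq:sub},
\[
\hat h(z)\ge\hat h(w)+d(w,z)\ge\hat h(w)+\varphi_N(z)-\varphi_N(w)-\tau.
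\]
Hence $U(z)\ge U(w)-\tau\ge-a$.
\end{proof}

\begin{lemma}\label{lem:ceiling}
On $\cG$, we have $U\le a$ at all lattice points of $N\Omega$.
\end{lemma}

\begin{proof}
Deleting rings keeps open paths open. So \eqref{eq:triangle} and Lemma~\ref{lem:bulk}(ii) give
\begin{equation}\label{eq:typical}
\hat h(z)\le\hat h(w)+g(z-w)+\tau
\end{equation}
for lattice points $w,z$ in the same box with $w$ no later than $z$.

On an active column block, $\hat h$ is constant. On an inactive one, \eqref{eq:rule} and \eqref{eq:typical} give $U\le-a+5\tau$. Recall that $\varphi_N$ increases in time. It follows that if the site $x$ is covered by column blocks from time $s\in\tau\ZZ$ to time $t$, then
\begin{equation}\label{eq:column}
\hat h(t,x)\le\max\{\hat h(s,x),\ \varphi_N(t,x)-a+5\tau\}.
\end{equation}
In particular, $U\le0$ on the vertical sides of all boxes, since these are covered from time zero.

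We show, by induction over the rows of boxes, that
\begin{equation}\label{eq:induction}
U(t,x)\le a-\tau\qquad\text{for }x\in\tau\ZZ.
\end{equation}
The lemma then follows from the Lipschitz property. The bound holds at time zero. Suppose that it holds on the bottom of a box $B$.

If $B$ is irregular, \eqref{eq:column} gives \eqref{eq:induction} throughout $B$. If $B$ is frozen with gradient $(0,0)$, compare $\hat h(t,x)$ with its value on the right side of $B$, which is no smaller. This gives $U\le2\tau$. If the gradient is $(0,1)$, comparison with the left side gives the same bound.

Suppose that $B$ is regular. During its first $K_0\tau$ units of time, \eqref{eq:induction} again follows from \eqref{eq:column}. Over this period $\varphi_N$ increases by at least $\kappa K_0\tau-2\tau\ge2a$ at every site. So \eqref{eq:column} gives $U\le-a+6\tau$ on the bottom and the vertical sides of $B^*$. Writing $V=\hat h-\ell$, we have
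\begin{equation}\label{eq:boundary}
V\le-a+7\tau\quad\text{on the bottom and vertical sides of }B^*.
\end{equation}
We shall use repeatedly that $g(t,x)-\kappa t-\rho x\le t/4+|x|$.

We claim that $V\le-a+9\tau$ at every node $z'\in B^*$. Argue by induction along each line, and let $z$ be the previous node. There are three cases.
\begin{itemize}
\item The block based at $z$ is not used. Then $z'$ is on the bottom of $B^*$ or within $2\tau$ of a vertical side, and \eqref{eq:boundary} applies.
\item The block is active. Then $A_S$ holds for the thinned rings, and $V(z')\le V(z)$.
\item The block is inactive. Then $V(z)\le-a+4\tau$, and \eqref{eq:typical} gives $V(z')\le-a+7\tau$.
\end{itemize}
This proves the claim.

It remains to fill in between the lines. Let $\zeta$ be the $P$-periodic function which starts from $\zeta(0)=0$, rises with slope $r_2-\rho$ to height $A$, and returns to zero with slope $r_1-\rho$. Put
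\[
Z(t,x)=\ell(t,x)+\zeta(x-\lambda t).
\]
On the rising pieces $\nabla Z=(f(r_2),r_2)$, and on the falling pieces $\nabla Z=(f(r_1),r_1)$.

Take a lattice point $z\in B^*$, lying in a piece with slope $r\in\{r_1,r_2\}$. Move backward in time from $z$ along the line of velocity $2r-1$. Since $2r_1-1<\lambda<2r_2-1$, we stay in the same piece and approach the slow line which bounds it. Stop on reaching that line or the boundary of $B^*$, at a point $w_0$. As $g(1,2r-1)=r^2=f(r)+r(2r-1)$, we have
\[
g(z-w_0)=Z(z)-Z(w_0)\le\ell(z)-\ell(w_0)+A.
\]
There is a lattice point $w\in B^*$, no later than $w_0$ and with $\|w-w_0\|_\infty\le2\tau$, which is either a node or a point covered by \eqref{eq:boundary}. Thus $V(w)\le-a+9\tau$. By \eqref{eq:typical} and the subadditivity of $g$,
\[
V(z)\le V(w)+\bigl[g(w_0-w)-\ell(w_0)+\ell(w)\bigr]+A+\tau\le-a+13\tau+A.
\]
Therefore $U(z)\le-a+14\tau+A=a-\tau$, which completes the induction.
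\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemmas~\ref{lem:floor} and~\ref{lem:ceiling}, whenever $\omega\in\cG$ there is a set $J$ with $\omega^J\in\cT_N(a)$. A union bound over deterministic sets $J$, together with the bound on the density of $\omega^J$, gives
\[
\PP(\cG)\le2^{O(N^2/a^2)}\,\PP(\cT_N(a))\prod_S\PP(A_S)^{-1}.
\]
The first factor is $\exp(o(N^2/a))$. By Lemma~\ref{lem:bulk} and \eqref{eq:cost},
\[
\liminf_{N\to\infty}\frac a{N^2}\log\PP(\cT_N(a))\ge-\frac12\iint_\Omega W(\nabla\varphi)-O(\eta).
\]
Letting $\eta\to0$ proves the second assertion.

For the first, take $\eta=\frac1{20}$ and $K=1$, and declare every box irregular. The proofs of Lemmas~\ref{lem:floor} and~\ref{lem:ceiling} then make no use of Assumption~\ref{ass:stall}. There are only column blocks, and their total length is $(20|\Omega|+o(1))N^2/a$. The same union bound finishes the proof.
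\end{proof}

\appendix
\section{Passage time estimates}\label{app:lpp}
Let $L(i,j)$ be the last passage time from $(1,1)$ to $(i,j)$ with i.i.d.\ rate one exponential weights. The function $d(0,\cdot)$ is the height function started from $x_+$. The standard correspondence between the two models gives, for integers $k>x_+$,
\begin{equation}\label{eq:lpp}
\PP\bigl(d(0,(t,x))\ge k\bigr)=\PP\bigl(L(k,k-x)\le t\bigr).
\end{equation}

We use the following results of Sepp\"al\"ainen \cite{Sep} and Johansson \cite{Joh}. For $i,j>0$, put $t_\pm=(\sqrt i\pm\sqrt j)^2$. If $t<t_+$, then $\PP(L(\lfloor ni\rfloor,\lfloor nj\rfloor)\le nt)$ decays at least exponentially in $n$. If $t>t_+$, then
\[
\lim_{n\to\infty}-\frac1n\log\PP\bigl(L(\lfloor ni\rfloor,\lfloor nj\rfloor)\ge nt\bigr)=\Phi(i,j,t):=\int_{t_+}^t\frac{\sqrt{(u-t_+)(u-t_-)}}u\,du.
\]
In closed form,
\begin{equation}\label{eq:Phi}
\Phi=\sqrt{(t-i-j)^2-4ij}-2i\operatorname{arcosh}\frac{t+i-j}{2\sqrt{it}}-2j\operatorname{arcosh}\frac{t+j-i}{2\sqrt{jt}}.
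\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:d}]
(a) For integers $i,j\ge1$, superadditivity gives $\PP(L(ni,nj)\ge nt)\ge\PP(L(i,j)\ge t)^n$. The integrand defining $\Phi$ is at least $1-\sqrt{t_+/u}$. Hence, for $t\ge t_+$,
\begin{equation}\label{eq:gauss}
\PP(L(i,j)\ge t)\le e^{-\Phi(i,j,t)}\le\exp\bigl(-(\sqrt t-\sqrt i-\sqrt j)^2\bigr).
\end{equation}
Put $t'=(\sqrt t-y-2)_+^2$, $\gamma=g(t',x)$ and $k=\lceil\gamma\rceil$. If $k\le x_+$, the event in question is empty. Otherwise $|x|<t'$ and $\sqrt\gamma+\sqrt{\gamma-x}=\sqrt{t'}$. Thus $\sqrt k+\sqrt{k-x}\le\sqrt{t'}+2=\sqrt t-y$, and the claim follows from \eqref{eq:lpp} and \eqref{eq:gauss}.

(b) Fix $(t/a,x/a)$ and take $k=\lceil g(t,x)+\eta a/2\rceil$. Then $(\sqrt k+\sqrt{k-x})^2$ exceeds $t$ by a positive multiple of $a$, so the probability in \eqref{eq:lpp} is exponentially small. The function $d(0,(t,x))$ is nondecreasing in $t$ and $1$-Lipschitz in $x$. A finite grid of values of $(t/a,x/a)$ therefore gives the uniform statement.

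(c) By \eqref{eq:lpp}, monotonicity and the continuity of $\Phi$, the rate is $\Phi(i,j,1)$ with $i=r_1r_2$ and $j=(1-r_1)(1-r_2)$. Here $t_+<1$, the square root in \eqref{eq:Phi} equals $r_2-r_1$, and $1+i-j=r_1+r_2$. The first $\operatorname{arcosh}$ is thus $\frac12\log(r_2/r_1)$. Similarly, the second is $\frac12\log((1-r_1)/(1-r_2))$. This is \eqref{eq:Psi}.
\end{proof}

\section{Ruling out shortcuts}\label{app:bulk}
We speed up all clocks by a factor so close to one that the cost is negligible. The gain absorbs the fluctuations of $d$ at a mesoscopic scale, and so errors do not accumulate along long paths.

\begin{proof}[Proof of Lemma~\ref{lem:bulk}]
Put $m=\lceil a^{3/2}\rceil$ and $\delta=a^{-3/5}$, and let
\[
\mathcal B=[0,(T+2)N]\times[-(X+T+2)N,(X+T+2)N].
\]
For an integer point $w\in\mathcal B$, let $F_w$ be the event that one of the following holds for some integer point $z=w+(t,x)$, with $t\ge1$ and with $z$ no later than $(T+2)N$:
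\begin{enumerate}[label=(\arabic*)]
\item $t=m$, $|x|<t$ and $d(w,z)<g(t,x)$;
\item $t<m$, $|x|<t$ and $d(w,z)<g(t,x)-a^{9/10}$;
\item $t,|x|\le K\tau+2$ and $d(w,z)>g(t,x)+\tau/2$.
\end{enumerate}
Let $\cG$ be the event that no $F_w$ occurs.

A path of duration $t$, displacement $x$ and cost below $g(t,x)$ must have $|x|<t$. It then has fewer than $2g(t,x)-x\le t$ hops. A path which refutes (3) has $O(a)$ hops. Hence $F_w$ depends only on rings within distance $\min\{m,(T+2)N\}$ of $w$. All of these lie in a rectangle $\mathcal B^+$ of area $O(N^2)$.

Let $\PP^\delta$ be the law under which the clocks in $\mathcal B^+$ have rate $1+\delta$. Under this law, a duration $t$ behaves as the duration $(1+\delta)t$. Take $y=a^{1/10}$. For $t\le m$ and large $a$,
\[
\bigl(\sqrt{(1+\delta)t}-y-2\bigr)_+^2\ge(1+\delta)t-O(a^{17/20})\ge t+\delta t-a^{9/10},
\]
and the right side is at least $m$ when $t=m$. By Lemma~\ref{lem:d}(a), each instance of (1) or (2) has probability at most $\exp(-a^{1/5})$. By Lemma~\ref{lem:d}(b), each instance of (3) has probability at most $e^{-ca}$. There are polynomially many instances, so $\PP^\delta(F_w)$ decays faster than any power of $a$.

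Each $F_w$ is jointly independent of all but $n_0=O(a^3)$ of the others. With $\xi=a^{-4}$, we have $\PP^\delta(F_w)\le\xi(1-\xi)^{n_0}$ for large $a$. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} gives
\[
\PP^\delta(\cG)\ge(1-a^{-4})^{O(N^2)}.
\]
The density $d\PP^\delta/d\PP$ has second moment $\exp(\delta^2\,O(N^2))$ under $\PP$. By the Cauchy--Schwarz inequality,
\[
\PP(\cG)\ge\PP^\delta(\cG)^2\exp\bigl(-O(N^2a^{-6/5})\bigr)=\exp\bigl(-o(N^2/a)\bigr).
\]

It remains to check (i) and (ii) on $\cG$. Suppose first that $w$ and $z$ have integer times. Then (ii) holds with error $\tau/2$, by (3). For (i), an open path from $w$ to $z$ with cost below $g(z-w)$ has fewer than $(T+1)N$ hops, so it stays in $\mathcal B$. Cut it into pieces of duration $m$ and at most one shorter piece. By (1), (2) and the subadditivity of $g$, its cost is at least $g(z-w)-a^{9/10}$.

Finally, $d((s,y),(t,x))$ cannot increase when the interval $[s,t]$ is shortened, because the discarded parts of a path can be replaced by direct hops at no greater cost. For general times, round inward for (i) and outward for (ii). If $[s,t]$ contains no integer, (i) follows instead from $d\ge(x-y)_+$. Rounding changes $g$ by at most $\frac12$, and $a^{9/10}+\frac12\le\tau$ for large $a$.
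\end{proof}

\end{document}
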